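\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb{C}}}\def\PP{{\mathbb{P}}}\def\QQ{{\mathbb{Q}}}
\def\ZZ{{\mathbb{Z}}}\def\FF{{\mathbb{F}}}
\def\cD{{\mathcal{D}}}\def\cL{{\mathcal{L}}}
\def\cO{{\mathcal{O}}}\def\cR{{\mathcal{R}}}
\def\fp{{\mathfrak{p}}}\def\fq{{\mathfrak{q}}}
\def\lra{\longrightarrow}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\title{Symbols determine complex function fields}
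\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{hyperref}
\begin{document}

\begin{abstract}
Bogomolov conjectured that a function field of dimension at least two over an
algebraically closed field is determined by its pro-$\ell$ abelian-by-central
Galois group. We prove this over the complex numbers in dimension at least five,
in a stronger form that only uses the vanishing of symbols modulo $\ell$. In
particular, such a field is determined by its Witt ring. The main step is a
Castelnuovo--de Franchis theorem with finite coefficients. We then show that in
dimension at least six, the field is already determined by its Brauer group
together with the set of classes of quaternion algebras.
\end{abstract}

\maketitle

\section{Introduction}

In 1991, Bogomolov proposed to recover the function field $K$ of a variety of
dimension at least two, over an algebraically closed field $k$, from a very small
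part of its absolute Galois group \cite{bog}. Fix a prime $\ell$ invertible in $k$.
Let $\Pi_K$ be the maximal abelian pro-$\ell$ quotient of this group, and
$\Pi^c_K$ its maximal pro-$\ell$ quotient of nilpotency class two. The conjecture
is that $\Pi_K^c$ determines $K$, up to purely inseparable extensions. Since $k$
is algebraically closed, no arithmetic Galois action is available.

When $k$ is the algebraic closure of a finite field, the conjecture was proved by
Bogomolov--Tschinkel \cite{bt1,bt2} and Pop \cite{pop1}. Over larger fields one
meets valuations that are nontrivial on $k$, and the known results use more data.
This can be the full Galois group when $k=\overline{\QQ}$ \cite{silberstein},
decomposition graphs and rational quotients \cite{pop2}, or integral Milnor
$K$-theory \cite{bt3,cp}. The closest result to ours is due to Topaz \cite{topaz}.
In dimension at least five, he reconstructs $K$ from its Milnor ring modulo
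$\ell$, provided the subgroups of $K^*/\ell$ that come from rational subfields
$k(t)$ are \emph{given}. To our knowledge the conjecture was open for $k=\CC$ in
every dimension.

From now on, a \emph{function field} is a finitely generated extension of an
uncountable algebraically closed field of characteristic zero, for instance of
$\CC$. Its \emph{dimension} is its transcendence degree. Two function fields need
not have the same field of constants.

\begin{theorem}\label{thm_galois}
Let $K$ and $L$ be function fields, with $\dim K\ge 5$. Every isomorphism
$\Pi_L\to\Pi_K$ that lifts to an isomorphism $\Pi^c_L\to\Pi^c_K$ is induced, up to
an $\ell$-adic unit, by a unique isomorphism of fields $K\to L$.
\end{theorem}

We deduce this from a statement modulo $\ell$. Set $V_K=K^*/K^{*\ell}$, and denote
by $(x,y)\in \Br(K)[\ell]$ the symbol of $x,y\in V_K$.

\begin{theorem}\label{thm_symbols}
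Let $K$ and $L$ be function fields, with $\dim K\ge 5$. Let $\sigma:V_K\to V_L$ be
a group isomorphism such that $(x,y)=0$ if and only if $(\sigma x,\sigma y)=0$.
Then $\sigma$ is induced, up to a scalar in $\FF_\ell^*$, by a unique isomorphism
of fields $K\to L$.
\end{theorem}

For $\ell=2$ this implies that $K$ is determined by its Witt ring of quadratic
forms (Corollary \ref{witt}). The new ingredient is Proposition \ref{cdf}: an
\emph{uncountable} subgroup of $V_K$ on which all symbols vanish comes from a
curve. It is an analogue of the theorem of Castelnuovo and de Franchis on isotropic
spaces of holomorphic one-forms (see \cite{catanese}). Once it is known, we follow
Topaz and conclude with the theorem of Evans--Hrushovski and Gismatullin on the
geometry of algebraic dependence.

The symbol is an alternating map, so quaternion algebras sit inside $\Br(K)[2]$
somewhat as the skew forms of rank two sit inside a second exterior power. By a
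classical theorem of Chow \cite{chow}, automorphisms of a Grassmannian of lines
come, with one exception, from the underlying vector space. Our last result is the
corresponding statement for Brauer groups. In it the group $V_K$ is no longer part
of the data.

\begin{theorem}\label{thm_brauer}
Let $K$ and $L$ be function fields of dimension at least six. Let
$\varphi:\Br(K)[2]\to\Br(L)[2]$ be a group isomorphism that induces a bijection
between the classes of quaternion algebras. Then $\varphi$ is induced by a unique
isomorphism of fields $K\to L$.
\end{theorem}

Consequently, two complex varieties of dimension at least six are birational, up to
an automorphism of $\CC$, exactly when the Brauer groups of their function fields
admit an isomorphism preserving the index. This is false for surfaces (Remark
\ref{surfaces}). Our methods do not reach Bogomolov's conjecture in dimensions two
to four, nor over countable fields.

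\smallskip
The text has three further sections. In section 2 we collect some facts on residues
and hyperplane sections, and we characterize the subgroups of $V_K$ defined by
pencils. In section 3 we deduce Theorems \ref{thm_symbols} and \ref{thm_galois}. In
section 4 we study linear maps that preserve skew forms of rank two, and groups of
quaternion algebras with a common splitting field. This reduces Theorem
\ref{thm_brauer} to Theorem \ref{thm_symbols}.

\section{Pencils and symbols}

In this section $K$ is a function field of dimension $n\ge 2$, with field of
constants $k$. Since $k^*$ is the largest divisible subgroup of $K^*$, isomorphisms
of function fields respect the constants. We fix a compatible system of roots of
unity and write $H^i(K)=H^i(K,\ZZ/\ell)$, so that $H^1(K)=V_K$ and
$H^2(K)=\Br(K)[\ell]$. We regard $V_K$ as a vector space, and use the same letter
for a function and its class.

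By the norm residue theorem of Merkurjev--Suslin, Rost and Voevodsky
\cite{ms,voevodsky}, the ring $H^*(K)$ is the quotient of the tensor algebra of
$V_K$ by the ideal generated by the tensors $x\otimes y$ such that $(x,y)=0$.

\subsection{Residues and hyperplane sections}
Our reference for residues is \cite{gs}. A prime divisor $D$ on a smooth model of
$K$ defines a valuation $v_D$ and a residue map
$\partial_D:H^i(K)\to H^{i-1}(k(D))$. A class $\alpha$ is \emph{unramified} along
$D$ if $\partial_D\alpha=0$, and then it has a restriction
$\alpha|_D\in H^i(k(D))$. If $x$ is a unit along $D$, then
\begin{equation}\label{residue}
\partial_D(x,y)=\pm\, v_D(y)\cdot x|_D .
\end{equation}

By Bertini's theorem, applied to a cyclic cover, a nonzero class in $V_K$ has a
nonzero restriction to a general hyperplane section of any given projective model.
In section 4 we will need a little more.

\begin{lemma}\label{lefschetz}
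Let $Y$ be a normal variety of dimension at least four with a finite morphism to
$\PP^N$, and let $Y^\circ\subset Y$ be a smooth dense open subset. Let $D$ be the
preimage of a general hyperplane, and $D^\circ=D\cap Y^\circ$. Then
$H^1(Y^\circ,\ZZ/\ell)\to H^1(D^\circ,\ZZ/\ell)$ is bijective, and
$\Br(Y^\circ)[\ell]\to\Br(k(D))$ is injective.
\end{lemma}

\begin{proof}
By the Lefschetz theorem for quasi-finite maps \cite[II.1.2]{gm}, the restriction
$H^i(Y^\circ,\ZZ/\ell)\to H^i(D^\circ,\ZZ/\ell)$ is bijective for $i\le \dim Y-2$.
By \cite[Theorem 1]{rs}, the restriction $\Cl(Y)\to \Cl(D)$ is bijective, so
$\Pic(Y^\circ)\to\Pic(D^\circ)$ is onto. The Kummer sequence then shows that
$\Br(Y^\circ)[\ell]$ injects in $\Br(D^\circ)$, which is a subgroup of $\Br(k(D))$.
\end{proof}

Suppose the data are defined over a countable algebraically closed subfield
$k_0\subset k$. Then such statements on general hyperplanes hold for every
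hyperplane that is generic over $k_0$. Indeed these hyperplanes are Zariski dense,
and they are conjugate under $\mathrm{Aut}(k/k_0)$.

\subsection{The subgroup defined by a pencil}
A \emph{pencil} is a subfield $k\subset F\subset K$ of transcendence degree one
that is algebraically closed in $K$. It is realized by a morphism $X\to C$ from a
model of $K$ to a curve, whose fibers $X_c$ are integral for all but finitely many
$c$. The group $V_F=F^*/F^{*\ell}$ is uncountable and embeds in $V_K$.

\begin{lemma}\label{fibers}
If $y\in V_K$ restricts to zero on infinitely many fibers $X_c$, then $y\in V_F$.
\end{lemma}

\begin{proof}
Let $\overline{F}$ be an algebraic closure of $F$. If $y$ were not an $\ell$-th
power in $K\overline{F}$, the cyclic cover defined by $y$ would have geometrically
integral generic fiber over $C$. It would then be integral over almost all the
$X_c$, against our hypothesis. So $y$ defines a character of
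$\Gal(K\overline{F}/K)=\Gal(\overline{F}/F)$, that is, an element of $V_F$.
\end{proof}

We call a subgroup $A\subset V_K$ \emph{isotropic} if $(x,y)=0$ for all $x,y\in A$.

\begin{lemma}\label{maximal}
The subgroup $V_F$ is maximal isotropic.
\end{lemma}

\begin{proof}
It is isotropic by Tsen's theorem. Suppose that $(y,u)=0$ for all $u\in V_F$.
Taking for $u$ a uniformizer at $c$, we get from \eqref{residue} that $y|_{X_c}=0$
for almost all $c$. Lemma \ref{fibers} applies.
\end{proof}

\begin{lemma}\label{independent}
Pencils $F_1,\ldots,F_r$ are algebraically independent over $k$ if and only if
there exist $x_i\in V_{F_i}$ whose product in $H^r(K)$ is nonzero. In particular,
distinct pencils define distinct subgroups.
\end{lemma}

\begin{proof}
If the pencils are dependent, their compositum has cohomological dimension smaller
than $r$, and all these products vanish. Otherwise choose nonconstant functions
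$t_i\in F_i$. At a general point $P$ of a model of $K$, the functions
$x_i=t_i-t_i(P)$ are part of a regular system of parameters. The iterated residue
of their product along $x_1=0$, then $x_1=x_2=0$, and so on, is $\pm 1$.
\end{proof}

\subsection{A Castelnuovo--de Franchis theorem}

\begin{prop}\label{cdf}
Every uncountable isotropic subgroup $A\subset V_K$ is contained in $V_F$ for some
pencil $F$.
\end{prop}

\begin{proof}
Let $X$ be a smooth projective model of $K$. Let $\cD$ be the set of prime divisors
$D\subset X$ such that $v_D$ is nonzero modulo $\ell$ on $A$. The kernel of
$V_K\to\Div(X)/\ell$ is the finite group $\Pic(X)[\ell]$, so $\cD$ is uncountable.
Since $A$ is isotropic, formula \eqref{residue} gives
\begin{equation}\label{trivial}
x|_D=0\qquad\text{whenever $D\in\cD$ and $x\in A$ is a unit along $D$.}
\end{equation}

The Hilbert scheme of $X$ has countably many components, so one of them contains
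infinitely many points of $\cD$. Take a positive dimensional component of the
closure of these points, and shrink it. We get a smooth irreducible variety $T$ of
positive dimension, parametrizing distinct prime divisors $D_t$, in which
$$\Sigma=\{t\in T\mid D_t\in\cD\}$$
is Zariski dense. The total space $I\subset X\times T$ of this family is integral
and dominates $X$. Let $I^\circ\subset I$ be the dense open subset on which both
projections are smooth, and set
$$\Omega=\Big\{(P,t,t')\in I^\circ\times_X I^\circ \;\Big|\;
T_PD_t\ne T_PD_{t'}\Big\}.$$

We claim that $\Omega$ is empty. Suppose not. By transversality $\Omega$ is smooth
over $T\times T$, so for some $s\in\Sigma$ the variety
$\Omega_s=\{(P,t')\mid (P,s,t')\in\Omega\}$ is nonempty. It is smooth over $T$. It
is also smooth over $D_s$, being open in $I^\circ\times_XD_s$. Choose a function
$x$ with class in $A$ such that $v_{D_s}(x)$ is prime to $\ell$. The pairs
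$(P,t')\in\Omega_s$ for which $D_s$ is the only component of $\divi(x)$ through $P$
form a nonempty open subset. Its image in $T$ is open, so we can find such a pair
with $t'\in\Sigma$. Then $x$ is a unit along $D_{t'}$, and near $P$ its restriction
to $D_{t'}$ has order $v_{D_s}(x)$ along $D_s\cap D_{t'}$. This contradicts
\eqref{trivial} and proves the claim.

Therefore, for $(P,t)\in I^\circ$, the hyperplane $T_PD_t$ only depends on $P$. By
descent along the smooth morphism $I^\circ\to X$, these hyperplanes form a corank
one subbundle of $T_X$ over the image of $I^\circ$. In characteristic zero, at most
one germ of smooth hypersurface at a given point is everywhere tangent to such a
subbundle, since it is swept out by the formal flows of the sections of the
subbundle. So $I^\circ\to X$ is injective, and $I\to X$ is birational.

It follows that $T$ is a curve and that $F=k(T)\subset k(I)=K$ is a pencil, with
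fibers $D_t$. By \eqref{trivial}, any $x\in A$ restricts to zero on infinitely many
of these fibers. Hence $x\in V_F$ by Lemma \ref{fibers}.
\end{proof}

Together with Lemmas \ref{maximal} and \ref{independent}, this yields:

\begin{coro}\label{pencils}
The map $F\mapsto V_F$ is a bijection from the set of pencils of $K$ to the set of
uncountable maximal isotropic subgroups of $V_K$.
\end{coro}

\section{From symbols to fields}

In this section we prove Theorems \ref{thm_symbols} and \ref{thm_galois}. The
passage from the subgroups $V_F$ to the field, through algebraic dependence, is the
strategy of \cite{topaz}.

\subsection{The geometry of pencils}
The next result was proved by Evans and Hrushovski for algebraically closed fields
\cite{eh}, and extended to arbitrary extensions by Gismatullin
\cite{gismatullin}. We only state the case we need. It is the source of the bound
on the dimension.

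\begin{theorem}[Evans--Hrushovski, Gismatullin]\label{ehg}
Let $K$ and $L$ be function fields, with $\dim K\ge 5$. Consider a bijection from
the pencils of $K$ to the pencils of $L$, under which a finite family is
algebraically independent if and only if its image is. Then there is an isomorphism
of fields $\iota:K\to L$ such that this bijection is $F\mapsto\iota(F)$.
\end{theorem}

In order to compare $\iota$ with a given linear map we use the following lemma.

\begin{lemma}\label{scalar}
Suppose that $\dim K\ge 3$.
\begin{enumerate}
\item An endomorphism of $V_K$ that maps each $V_F$ into itself is a scalar.
\item An automorphism of $K$ that acts on $V_K$ by a scalar is the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a pair $x,y\in K$ \emph{good} if $k(x,y)$ has transcendence degree two and is
algebraically closed in $K$. Let $z\in K^*$, and write $z=a/b$, where $a,b$ are
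sections of a very ample line bundle on a smooth projective model $X$. Let $s,s'$
be general sections. The fiber of $(a:s:s'):X\dashrightarrow\PP^2$ over a general
point $(1:\lambda:\mu)$ is dense in the intersection of the two general hyperplane
sections $s=\lambda a$ and $s'=\mu a$. This intersection is irreducible of positive
dimension by Bertini's theorem. So the pair $a/s,\,s'/s$ is good, and so is the
pair $b/s,\,s'/s$.

(1) If $x,y$ is a good pair, then $V_{k(x,y)}$ embeds in $V_K$, and $k(x)$, $k(y)$,
$k(x/y)$ are pencils. Unique factorization in $k[x,y]$ shows that
$$V_{k(x/y)}\cap\big(V_{k(x)}+V_{k(y)}\big)=\langle x/y\rangle .$$
So $x/y$ is an eigenvector of our endomorphism. The pairs $xy,y$ and $xy,x$ are
also good, hence $x$ and $y$ are eigenvectors. They are linearly independent and
$x/y$ is an eigenvector, so they have the same eigenvalue. Thus $a/s$, $s'/s$ and
$b/s$ lie in one eigenspace, which also contains $z$. Every vector lies in an
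eigenspace, and the claim follows.

(2) Let $\iota$ be such an automorphism. By Lemma \ref{independent} it preserves
every pencil. If $k(x)$ is a pencil, then $\iota(x)$ is a generator of $k(x)$ whose
class in $V_{k(x)}$ is a multiple of the class of $x$. So
$\iota(x)\in k^*x^{\pm1}$, and likewise $\iota(x)+1\in k^*(x+1)^{\pm 1}$. These two
conditions force $\iota(x)=x$. In particular $\iota$ fixes $a/s$ and $b/s$, hence
$z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_symbols}]
By the norm residue theorem, $\sigma$ extends to a ring isomorphism
$H^*(K)\to H^*(L)$. In particular $H^5(L)\neq 0$, so $\dim L\ge 5$. By Corollary
\ref{pencils}, $\sigma$ induces a bijection between the pencils of $K$ and those of
$L$. By Lemma \ref{independent}, this bijection satisfies the hypothesis of Theorem
\ref{ehg}. We get an isomorphism $\iota:K\to L$ such that
$\sigma(V_F)=V_{\iota(F)}$ for every pencil $F$. By Lemma \ref{scalar},
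$\iota_*^{-1}\sigma$ is a scalar and $\iota$ is unique.
\end{proof}

\subsection{Galois groups and Witt rings}

\begin{proof}[Proof of Theorem \ref{thm_galois}]
Kummer theory identifies $\Hom(\Pi_K,\ZZ_\ell)$ with
$\widehat{K}=\varprojlim K^*/K^{*\ell^j}$. This module is torsion free, and
$\widehat{K}/\ell^j=H^1(K,\ZZ/\ell^j)$. The cup product of two characters with
values in $\ZZ/\ell^j$ vanishes exactly when they are the superdiagonal entries of
a representation of the absolute Galois group by upper unitriangular $3\times 3$
matrices over $\ZZ/\ell^j$. Such a representation factors through $\Pi^c_K$. So an
isomorphism as in the statement induces an isomorphism
$\sigma:\widehat{K}\to\widehat{L}$ that preserves the vanishing of cup products
modulo $\ell^j$, in both directions and for every $j$.

By Theorem \ref{thm_symbols} we may suppose that $L=K$ and that $\sigma$ is the
identity modulo $\ell$. We must show that $\sigma$ is a scalar. Suppose that
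$\sigma=1+\ell^j\delta$ for some $j\ge 1$. Let $F$ be a pencil and $x,y\in F^*$.
The cup product of $x$ and $y$ vanishes modulo $\ell^{j+1}$, so the same is true
for $\sigma x$ and $\sigma y$. Expanding, and using that
$\Br(K)[\ell]\to\Br(K)[\ell^{j+1}]$ is injective, we get
$$(\delta x,y)+(x,\delta y)=0\qquad\text{in } H^2(K).$$
Fix $x$, let $X_c$ be a general fiber of the pencil, and take for $y$ a uniformizer
at $c$. The second term has no residue along $X_c$, because $x$ is constant there.
So $\delta x$ restricts to zero on $X_c$, and $\delta x\in V_F$ by Lemma
\ref{fibers}.

By Lemma \ref{scalar}, $\delta$ is a scalar modulo $\ell$. Dividing $\sigma$ by an
element of $1+\ell^j\ZZ_\ell$, we make it the identity modulo $\ell^{j+1}$. In the
limit we find that $\sigma$ is a scalar. Uniqueness already holds modulo $\ell$.
\end{proof}

\begin{coro}\label{witt}
Let $K$ and $L$ be function fields, with $\dim K\ge 5$. If their absolute Galois
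groups are isomorphic, or if their Witt rings are isomorphic, then $K\simeq L$.
\end{coro}

\begin{proof}
The first case follows from Theorem \ref{thm_galois}. By Harrison's criterion
\cite{pscl}, an isomorphism of Witt rings yields an isomorphism of the groups of
square classes that preserves the splitting of quaternion algebras in both
directions. So Theorem \ref{thm_symbols} applies with $\ell=2$.
\end{proof}

\section{Quaternion algebras and skew forms of rank two}

In this section $\ell=2$, so that the symbols are exactly the classes of quaternion
algebras. Since $-1$ is a square, $(x,x)=0$ for all $x$. Recall that a Brauer class
is split by adjoining $\sqrt{a}$ if and only if it is of the form $(a,b)$. We fix
$\varphi$ as in Theorem \ref{thm_brauer}, we set $m=\dim L\ge 6$, and $k$ now
denotes the field of constants of $L$. Our goal is the following statement.

\begin{prop}\label{squareroot}
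There is a linear map $\eta:V_K\to V_L$ such that $\varphi(x,y)=(\eta x,\eta y)$
for all $x,y\in V_K$.
\end{prop}

We first construct $\eta$ after localizing $L$ at a complete flag, where the
question is one of linear algebra. We then find $\eta x$ globally, as a common
splitting field of all the algebras $\varphi(x,y)$.

\subsection{Linear maps preserving rank two}
The next lemma is a variant of the theorems of Chow and Westwick
\cite{chow,westwick}, in which the map may have a large kernel. A bivector is
\emph{decomposable} if it is of the form $u\wedge u'$, possibly zero.

\begin{lemma}\label{linear}
Let $V$ and $\Lambda$ be vector spaces over $\FF_2$, with $\dim\Lambda\ge 6$. Let
$\beta:\wedge^2V\to\wedge^2\Lambda$ be a surjective linear map that sends
decomposable bivectors to decomposable bivectors. Then $\beta=\wedge^2\eta$ for a
surjective linear map $\eta:V\to\Lambda$.
\end{lemma}

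\begin{proof}
Write $b(x,y)=\beta(x\wedge y)$. The bivectors $b(x,y)$, $b(x,z)$ and their sum are
decomposable, so $b(x,y)\wedge b(x,z)=0$. Therefore $b(x,y)\wedge b(z,w)$ is an
alternating function of its four arguments, and in particular a symmetric one.

Since $\beta$ is onto and $\wedge^6\Lambda\ne 0$, we can find $a_1,\ldots,a_6\in V$
such that the bivectors $b_{ij}=b(a_i,a_j)$ satisfy
$b_{12}\wedge b_{34}\wedge b_{56}\ne 0$. This product does not change when the
indices are permuted. So each $b_{ij}$ with $i\neq j$ defines a plane $P_{ij}$,
three planes with disjoint indices are independent, and two planes with a common
index meet.

The plane $P_{13}$ meets $P_{12}$ and $P_{34}$, so it lies in $P_{12}\oplus P_{34}$
and cuts $P_{12}$ along a line. Similarly $P_{15}\subset P_{12}\oplus P_{56}$.
Hence $P_{13}\cap P_{15}\subset P_{12}$, and $P_{12}$, $P_{13}$, $P_{15}$ meet
pairwise along one and the same line. By symmetry, for each $i$ the five planes
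$P_{ij}$ contain a common nonzero vector $\theta_i$. These vectors are distinct,
since for example $P_{13}\cap P_{24}=0$. We conclude that
$b_{ij}=\theta_i\wedge\theta_j$, and that $\theta_1,\ldots,\theta_6$ are
independent. Complete them to a basis of $\Lambda$.

Let $x\in V$. We have $b(x,a_i)\wedge\theta_i\wedge\theta_j=0$ for all $j\neq i$.
So modulo $\theta_i$ the bivector $b(x,a_i)$ is killed by five independent vectors,
and must vanish. Write $b(x,a_i)=u_i\wedge\theta_i$. For distinct $i,j,h$, the
identity $b(x,a_i)\wedge b_{jh}=b(x,a_j)\wedge b_{ih}$ reads
$$(u_i+u_j)\wedge\theta_i\wedge\theta_j\wedge\theta_h=0.$$
Varying $h$, we get $u_i+u_j\in\langle\theta_i,\theta_j\rangle$. Thus the
coefficient of a basis vector $e$ in $u_i$ is the same for all $i$ such that
$\theta_i\ne e$. These coefficients define the unique vector $\eta x$ such that
$b(x,a_i)=\eta x\wedge\theta_i$ for all $i$. By uniqueness $\eta$ is linear.
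Finally, for $i\ne j$,
$$b(x,y)\wedge\theta_i\wedge\theta_j=b(x,a_i)\wedge b(y,a_j)
=\eta x\wedge\eta y\wedge\theta_i\wedge\theta_j .$$
A bivector killed by all the $\theta_i\wedge\theta_j$ is zero, so
$b(x,y)=\eta x\wedge\eta y$. The map $\eta$ is onto because $\beta$ is.
\end{proof}

\subsection{Localizing at a flag}
A \emph{flag} $\fp$ of $L$ is a closed point of a smooth model, together with an
ordered regular system of parameters $z_1,\ldots,z_m$. It defines a valuation of
$L$ with residue field $k$ and value group $\ZZ^m$, ordered lexicographically. We
write
$$\nu_\fp:V_L\lra\Lambda:=\FF_2^m$$
for its reduction modulo two. We say that $\fp$ is a flag \emph{along} the prime
divisor $D$ with local equation $z_1=0$. The first coordinate of $\nu_\fp$ is then
$v_D$ modulo two.

The cohomology ring of the henselization $L_\fp$ is $\wedge^*\Lambda$. We denote by
$\alpha\mapsto\alpha_\fp$ the restriction map $\Br(L)[2]\to\wedge^2\Lambda$. It
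sends $(a,b)$ to $\nu_\fp(a)\wedge\nu_\fp(b)$, so it is onto. If $\fp$ is a flag
along $D$, the contraction of $\alpha_\fp$ with the first coordinate is the value
of $\partial_D\alpha$ at the induced flag of $k(D)$.

Since symbols generate $\Br(K)[2]$, Lemma \ref{linear} applies to the map
$x\wedge y\mapsto\varphi(x,y)_\fp$. For each flag we obtain a surjective linear map
$\eta_\fp:V_K\to\Lambda$ such that
\begin{equation}\label{local}
\varphi(x,y)_\fp=\eta_\fp x\wedge\eta_\fp y .
\end{equation}

\begin{lemma}\label{epsilon}
The first coordinate of $\eta_\fp$ is the same for all flags $\fp$ along a given
prime divisor $D$.
\end{lemma}

\begin{proof}
Suppose that two flags $\fp,\fq$ along $D$ give distinct first coordinates
$\epsilon_\fp,\epsilon_\fq$. Both are nonzero linear forms. A vector space is never
the union of two proper subspaces. So we can choose $x\in\ker\epsilon_\fp$ with
$\epsilon_\fq(x)=1$ and $\eta_\fp x\ne 0$, and then $y\in\ker\epsilon_\fp$ with
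$\eta_\fp y\notin\langle\eta_\fp x\rangle$ and
$\eta_\fq y\notin\langle\eta_\fq x\rangle$.

Write $\varphi(x,y)=(a,b)$. By \eqref{local}, $\nu_\fp(a)$ and $\nu_\fp(b)$ span
the same plane as $\eta_\fp x$ and $\eta_\fp y$. Hence $v_D(a)$ and $v_D(b)$ are
even. The same equality of planes at $\fq$ now gives $\epsilon_\fq(x)=0$, a
contradiction.
\end{proof}

We denote this nonzero linear form by $\epsilon_D:V_K\to\FF_2$. The next lemma lets
us move a flag to a general hyperplane section.

\begin{lemma}\label{move}
Let $\alpha\in\Br(L)[2]$ be nonzero at some flag. Let $Y\subset\PP^N$ be a smooth
projective model of $L$ on which $\alpha$ is unramified outside a simple normal
crossing divisor $\Delta$. Then, for a general hyperplane section $D$, there is a
flag $\fq$ along $D$ with $\alpha_\fq\ne 0$.
\end{lemma}

\begin{proof}
Let $P\in Y$ be a closed point, with parameters $z_1,\ldots,z_m$ such that $\Delta$
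is locally contained in $z_1\cdots z_m=0$. The cohomology of
$\Spec \cO^h_{Y,P}[1/z_1\cdots z_m]$ with coefficients in $\ZZ/2$ is the exterior
algebra on the classes $z_i$. So over the fraction field of the henselization
$\cO^h_{Y,P}$ we have
$$\alpha=\sum_{i<j}c_{ij}\,(z_i,z_j),$$
where $c_{ij}\in\FF_2$ is the iterated residue of $\alpha$ along $z_i=0$ and then
$z_i=z_j=0$.

Take for $P$ the center on $Y$ of a flag $\fp$ with $\alpha_\fp\ne 0$. Since
$\cO^h_{Y,P}$ embeds in $L_\fp$, some $c_{ij}$ is nonzero. So the iterated residue
of $\alpha$ is nonzero along some codimension two stratum $Z$ of $\Delta$. A
general $D$ meets $Z$ transversally at a point $Q$ that lies on only two components
of $\Delta$. If $z,z'$ are their local equations, the formula above, applied at
$Q$, gives $\alpha=(z,z')$. Any flag at $Q$ whose first three parameters are an
equation of $D$, $z$ and $z'$ has the required property.
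\end{proof}

\subsection{A common splitting field}
Subgroups of the Brauer group that consist of quaternion algebras arise in the
study of linkage, where they correspond to the \emph{tight} sets of \cite{cgv}.
They need not have a common quadratic splitting field, already over $\CC(x,y)$
\cite{ct}. We show that they do when they ramify along enough divisors.

\begin{prop}\label{slot}
Let $Y\subset\PP^N$ be a smooth projective model of $L$, and let
$S\subset\Br(L)[2]$ be a subgroup consisting of symbols. Suppose that for every $D$
in a dense open set $U$ of hyperplane sections, some element of $S$ is ramified
along $D$. Then there exists $a\in V_L$ such that $L(\sqrt{a})$ splits every
element of $S$.
\end{prop}

\begin{proof}
We may assume that the members of $U$ are smooth and irreducible. For each of them
choose $\alpha_D\in S$ with nonzero residue $\chi_D\in V_{k(D)}$. A symbol with
residue $\chi_D$ can be written $(u,b)$, where $u$ is a unit along $D$ with
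$u|_D=\chi_D$. So it is split by the unramified quadratic extension defined by
$\chi_D$, of the completion of $L$ along $D$. If $\alpha\in S$ is unramified along
$D$, this applies to both $\alpha_D$ and $\alpha+\alpha_D$. Therefore
\begin{equation}\label{split}
\alpha|_D \text{ is split by } k(D)(\sqrt{\chi_D})
\qquad\text{for all $\alpha\in S$ unramified along $D$.}
\end{equation}

Call a countable algebraically closed subfield $k_0\subset k$ \emph{admissible} if
$Y$ and $U$ are defined over $k_0$, as well as $\alpha_D$ for every $D\in U(k_0)$.
Taking an increasing union, we see that any countable subset of $k$ lies in an
admissible field. Fix such a field $k_0$, and a hyperplane section $H\in U(k)$ that
is generic over $k_0$. Below, a general $D\in U(k_0)$ means one in a suitable dense
open subset of $U$, which may depend on $H$. Such $D$ exist because $U(k_0)$ is
Zariski dense in $U(k)$.

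\smallskip\noindent{\it Step 1: the residues agree.}
Let $D\in U(k_0)$ and $W=D\cap H$, a smooth irreducible variety. The class
$\alpha_D$ is unramified along $H$, and the residue of $\alpha_D|_H$ along $W$ is
$\chi_D|_W$. This is nonzero by Bertini's theorem, since $H$ is generic. On the
other hand $\alpha_D|_H=(\chi_H,b)$ for some $b$, by \eqref{split}. For general $D$
the class $\chi_H$ is unramified along $W$, and \eqref{residue} gives
\begin{equation}\label{agree}
\chi_H|_{D\cap H}=\chi_D|_{D\cap H}.
\end{equation}

\smallskip\noindent{\it Step 2: the branch divisor of $\chi_H$ lies in a divisor
$B\subset Y$ defined over $k_0$.}
Let $R\subset H$ be a component of this branch divisor. A general $D\in U(k_0)$
meets $R$, generically transversally and outside the other components. So
$\chi_H|_{D\cap H}$ is ramified along $R\cap D$. By \eqref{agree}, $R\cap D$ lies
in the branch divisor of $\chi_D$, which is a proper closed subset of $D$ defined
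over $k_0$.

Suppose that $R$ lies in no proper closed subset of $Y$ defined over $k_0$. Spread
it out to an irreducible $k_0$-variety $\cR\subset Y\times T$, so that $R$ is
obtained from the generic fiber of $\cR\to T$ by extending scalars. Then $\cR$
dominates $Y$. For general $D\in U(k_0)$, the preimage $\cR_D$ of $D$ is
irreducible by Bertini's theorem, and it dominates $D$. It also dominates $T$,
since $R\cap D$ is nonempty. Hence the generic fiber of $\cR_D\to T$ dominates $D$.
This means that $R\cap D$ lies in no proper closed subset of $D$ defined over
$k_0$, a contradiction.

\smallskip\noindent{\it Step 3: conclusion.}
By Step 2, $\chi_H$ belongs to $H^1(H\setminus B,\ZZ/2)$. By Lemma \ref{lefschetz}
it is the restriction of a class $a\in H^1(Y\setminus B,\ZZ/2)$. This class is
defined over $k_0$, because \'etale cohomology does not change under extension of
algebraically closed fields. By \eqref{agree} and Bertini's theorem,
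\begin{equation}\label{achi}
a|_D=\chi_D\qquad\text{for general } D\in U(k_0).
\end{equation}
Let $\alpha\in S$ be defined over $k_0$, and let $Y'$ be the normalization of $Y$
in $L(\sqrt a)$. By \eqref{split}, the pull-back of $\alpha$ vanishes on the
preimage of $H$ in $Y'$. By Lemma \ref{lefschetz}, applied to $Y'$, this pull-back
is zero.

An arbitrary $\alpha\in S$ is defined over some admissible field $k_1\supset k_0$.
So it is split by $L(\sqrt{a_1})$, where $a_1$ is the class constructed from $k_1$.
By \eqref{achi}, $a$ and $a_1$ have the same restriction to a general
$D\in U(k_0)$. Hence $a_1=a$.
\end{proof}

\subsection{Recovering the multiplicative group}

\begin{proof}[Proof of Proposition \ref{squareroot}]
Let $V^0\subset V_K$ be the intersection of the kernels of all the $\eta_\fp$. It
is a proper subspace. For $x\in V_K$ consider the group of symbols
$$S_x=\{\varphi(x,y)\mid y\in V_K\}.$$

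\smallskip\noindent{\it Step 1: definition of $\eta$ outside $V^0$.}
Let $x\notin V^0$. By \eqref{local}, some $\alpha\in S_x$ is nonzero at some flag.
Choose a model $Y$ as in Lemma \ref{move}. For a general hyperplane section $D$ we
get a flag $\fq$ along $D$ with $\alpha_\fq\neq 0$, and hence $\eta_\fq x\ne 0$.
Since $\eta_\fq$ is onto, we can choose $y$ so that $\eta_\fq x\wedge\eta_\fq y$
has nonzero contraction with the first coordinate. Then $\varphi(x,y)$ is ramified
along $D$. So Proposition \ref{slot} provides a class $\eta x\in V_L$ such that
every element of $S_x$ is of the form $(\eta x,b)$.

At any flag $\fp$, this gives
$\eta_\fp x\wedge\Lambda\subset\nu_\fp(\eta x)\wedge\Lambda$. Consequently
\begin{equation}\label{compare}
\eta_\fp x=\nu_\fp(\eta x)\qquad\text{whenever }\eta_\fp x\neq 0 .
\end{equation}

\smallskip\noindent{\it Step 2: linearity.}
Keep $x$, $D$ and $\fq$ as above. As $D$ is general, $\eta x$ is a unit along $D$,
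so $\epsilon_D(x)=0$ by \eqref{compare}. Let $t\in V_K$ be any element with
$\epsilon_D(t)=1$. The contraction of $\varphi(x,t)_\fq$ with the first coordinate
is $\eta_\fq x\ne 0$, so $\varphi(x,t)$ is ramified along $D$. Since it is of the
form $(\eta x,b)$, we get
\begin{equation}\label{etaD}
\partial_D\varphi(x,t)=(\eta x)|_D .
\end{equation}

Now let $V^1\subset V_K$ be a finite subspace that is not contained in $V^0$. It is
spanned by $V^1\setminus V^0$. We can choose the same $Y$ and the same $D$ for all
$x\in V^1\setminus V^0$, and by Lemma \ref{epsilon} also the same $t$. We may
further assume that restriction to $D$ is injective on the span of
$\eta(V^1\setminus V^0)$. The left hand side of \eqref{etaD} is linear in
$x\in V^1$. So $\eta$ extends uniquely to a linear map on $V^1$. These extensions
are compatible and define a linear map $\eta:V_K\to V_L$. By \eqref{compare} and
linearity,
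$$\eta_\fp=\nu_\fp\circ\eta\qquad\text{for every flag } \fp .$$

\smallskip\noindent{\it Step 3: the formula.}
Consider the alternating bilinear map
$$\delta(x,y)=\varphi(x,y)+(\eta x,\eta y).$$
Its values vanish at every flag, and for $x\notin V^0$ they are of the form
$(\eta x,b)$. Let $D$ be any prime divisor on a smooth projective model $Y$, and
let $\fp$ be a flag along $D$. Suppose that $\epsilon_D(x)=0$ and $\eta_\fp x\ne0$.
Then $v_D(\eta x)$ is even, and $\partial_D\delta(x,y)$ is either zero or
$(\eta x)|_D$. The second case would give $\delta(x,y)_\fp\neq 0$, so it does not
occur. Such elements $x$ span the hyperplane $\ker\epsilon_D$. An alternating map
whose radical contains a hyperplane is zero, so $\partial_D\delta=0$.

By purity, $\delta$ takes its values in $\Br(Y)[2]$. Now let $D$ be a general
hyperplane section of $Y$, so that $\Br(Y)[2]$ injects in $\Br(k(D))$ by Lemma
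\ref{lefschetz}. If $\epsilon_D(x)=1$, the extension $L(\sqrt{\eta x})$ splits
$\delta(x,y)$. It is totally ramified along $D$, so its residue field is $k(D)$.
Hence $\delta(x,y)|_D=0$, and $\delta(x,y)=0$. The elements $x$ with
$\epsilon_D(x)=1$ span $V_K$, so $\delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_brauer}]
First observe that a linear map $\theta:V_K\to V_K$ such that
$(\theta x,\theta y)=(x,y)$ for all $x,y$ must be the identity. Indeed, let
$x\ne 0$, let $D$ be a general hyperplane section of a model of $K$, and let $y$ be
a uniformizer along $D$. By \eqref{residue}, the nonzero class $x|_D$ is a multiple
of $(\theta x)|_D$, hence equal to it. By Bertini's theorem $\theta x=x$. The same
holds for $L$.

Apply Proposition \ref{squareroot} to $\varphi$ and to $\varphi^{-1}$. By this
observation, the two resulting linear maps are inverse to each other. So
$\eta:V_K\to V_L$ is an isomorphism, and $(x,y)=0$ if and only if
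$(\eta x,\eta y)=0$. By Theorem \ref{thm_symbols}, $\eta$ is induced by an
isomorphism of fields $\iota:K\to L$. Since symbols generate $\Br(K)[2]$, the map
$\varphi$ is induced by $\iota$ as well. Finally, an automorphism of $K$ that acts
trivially on $\Br(K)[2]$ acts trivially on $V_K$ by the same observation. It is
then the identity by Lemma \ref{scalar}.
\end{proof}

\begin{remark}\label{surfaces}
Some bound on the dimension is necessary. For the function field of a complex
surface, every class in $\Br(K)[2]$ is the class of a quaternion algebra, since
period and index coincide \cite{dejong}. Moreover $\Br(K)[2]$ is an $\FF_2$-vector
space with the cardinality of the continuum. So an isomorphism $\varphi$ as in
Theorem \ref{thm_brauer} exists for any two complex surfaces.
\end{remark}

\medskip\noindent{\it Question.}
Corollary \ref{pencils} holds in every dimension $n\ge 2$. Can one deduce Theorem
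\ref{thm_symbols} from it in dimensions two, three and four, where Theorem
\ref{ehg} is not available? Does Theorem \ref{thm_brauer} hold in every dimension
at least three?

\begin{thebibliography}{PSCL94}

\bibitem[Bog91]{bog}
Fedor A. Bogomolov, \emph{On two conjectures in birational algebraic geometry},
Algebraic geometry and analytic geometry (Tokyo, 1990), Springer, 1991, pp.~26--52.

\bibitem[BT08]{bt1}
Fedor Bogomolov and Yuri Tschinkel, \emph{Reconstruction of function fields},
Geom. Funct. Anal. \textbf{18} (2008), 400--462.

\bibitem[BT09]{bt3}
Fedor Bogomolov and Yuri Tschinkel, \emph{Milnor $K_2$ and field homomorphisms},
Surveys in differential geometry XIII, International Press, 2009, pp.~223--244.

\bibitem[BT11]{bt2}
Fedor Bogomolov and Yuri Tschinkel, \emph{Reconstruction of higher-dimensional
function fields}, Mosc. Math. J. \textbf{11} (2011), 185--204.

\bibitem[Cat91]{catanese}
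Fabrizio Catanese, \emph{Moduli and classification of irregular Kaehler manifolds
(and algebraic varieties) with Albanese general type fibrations}, Invent. Math.
\textbf{104} (1991), 263--289.

\bibitem[CGV17]{cgv}
Adam Chapman, Shira Gilat, and Uzi Vishne, \emph{Linkage of quadratic Pfister
forms}, Comm. Algebra \textbf{45} (2017), 5212--5226.

\bibitem[Cho49]{chow}
Wei-Liang Chow, \emph{On the geometry of algebraic homogeneous spaces}, Ann. of
Math. (2) \textbf{50} (1949), 32--67.

\bibitem[CP21]{cp}
Anna Cadoret and Alena Pirutka, \emph{Reconstructing function fields from Milnor
$K$-theory}, Algebra Number Theory \textbf{15} (2021), 2261--2288.

\bibitem[CT19]{ct}
Adam Chapman and Jean-Pierre Tignol, \emph{Linkage of Pfister forms over
$\CC(x_1,\ldots,x_n)$}, Ann. K-Theory \textbf{4} (2019), 521--524.

\bibitem[dJ04]{dejong}
A. Johan de Jong, \emph{The period-index problem for the Brauer group of an
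algebraic surface}, Duke Math. J. \textbf{123} (2004), 71--94.

\bibitem[EH95]{eh}
David M. Evans and Ehud Hrushovski, \emph{The automorphism group of the
combinatorial geometry of an algebraically closed field}, J. London Math. Soc. (2)
\textbf{52} (1995), 209--225.

\bibitem[Gis08]{gismatullin}
Jakub Gismatullin, \emph{Combinatorial geometries of field extensions}, Bull.
Lond. Math. Soc. \textbf{40} (2008), 789--800.

\bibitem[GM88]{gm}
Mark Goresky and Robert MacPherson, \emph{Stratified Morse theory}, Ergeb. Math.
Grenzgeb. (3), vol.~14, Springer, 1988.

\bibitem[GS17]{gs}
Philippe Gille and Tam\'as Szamuely, \emph{Central simple algebras and Galois
cohomology}, second ed., Cambridge University Press, 2017.

\bibitem[MS82]{ms}
Alexander S. Merkurjev and Andrei A. Suslin, \emph{$K$-cohomology of
Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR
Ser. Mat. \textbf{46} (1982), 1011--1046.

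\bibitem[Pop12a]{pop1}
Florian Pop, \emph{On the birational anabelian program initiated by Bogomolov I},
Invent. Math. \textbf{187} (2012), 511--533.

\bibitem[Pop12b]{pop2}
Florian Pop, \emph{Recovering function fields from their decomposition graphs},
Number theory, analysis and geometry, Springer, 2012, pp.~519--594.

\bibitem[PSCL94]{pscl}
R. Perlis, K. Szymiczek, P. E. Conner, and R. Litherland, \emph{Matching Witts
with global fields}, Contemp. Math. \textbf{155} (1994), 365--387.

\bibitem[RS06]{rs}
G. V. Ravindra and V. Srinivas, \emph{The Grothendieck--Lefschetz theorem for
normal projective varieties}, J. Algebraic Geom. \textbf{15} (2006), 563--590.

\bibitem[Sil12]{silberstein}
Aaron M. Silberstein, \emph{Anabelian intersection theory I: the conjecture of
Bogomolov--Pop and applications}, arXiv preprint, 2012.

\bibitem[Top16]{topaz}
Adam Topaz, \emph{Reconstructing function fields from rational quotients of
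mod-$\ell$ Galois groups}, Math. Ann. \textbf{366} (2016), 337--385.

\bibitem[Voe11]{voevodsky}
Vladimir Voevodsky, \emph{On motivic cohomology with $\ZZ/l$-coefficients}, Ann.
of Math. (2) \textbf{174} (2011), 401--438.

\bibitem[Wes64]{westwick}
Roy Westwick, \emph{Linear transformations on Grassmann spaces}, Pacific J. Math.
\textbf{14} (1964), 1123--1127.

\end{thebibliography}

\end{document}
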